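\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heps}{\hat\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

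\begin{document}

\title[Saddle towers do not taper]{Saddle towers do not taper:\\
Regularity of stationary varifolds\\ below density three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a stationary integral $2$-varifold in $\R^3$ with no boundary modulo $2$ is a branched minimal immersion near every point of density less than three. No assumption is made on stability or topology, so the result applies to every limit of minimal surfaces with locally bounded area. Karcher's saddle towers show that the bound three is sharp.

As a consequence, an isolated singularity of an embedded minimal surface in $\R^3$ is removable if its density is less than three. This is the first case of the Isolated Singularities Conjecture beyond Allard's theorem. The proof turns the balancing conditions of gluing constructions into obstructions, which prevent catenoidal necks and Scherk handles from accumulating at a point.
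\end{abstract}

\maketitle

\section{Background}

Embedded minimal surfaces of large genus are often built from a singular model. Parallel sheets are joined by small catenoids~\cite{traizet}, and crossing sheets are resolved by saddle towers. The construction of Chen and Traizet~\cite{CT} is of the second kind. It produces triply periodic minimal surfaces that converge to $\mathsf G\times\R$, where $\mathsf G$ is a balanced planar graph.

This paper deals with the converse question: what can a limit of minimal surfaces look like, when nothing but the area is controlled?

Such a limit is a stationary integral varifold. By Allard's theorem~\cite{allard}, it is smooth near its points of density one. Density two is already a long-standing difficulty, because smaller and smaller necks might accumulate at a point. The structure theorems that we know in this case make a hypothesis that excludes necks from the start: stability~\cite{wick}, or a graphical or topological assumption~\cite{HS,BMW}.

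The simplest form of the problem is the Isolated Singularities Conjecture \cite[Conjecture~4]{MW}. It asserts that a properly embedded minimal surface in a punctured ball extends smoothly across the puncture. Gulliver and Lawson~\cite{GL} proved this for stable surfaces, and Meeks, P\'erez and Ros~\cite{MPR} proved it when $|x|^2$ times the Gauss curvature is bounded. Meeks and Wolf~\cite{MW} hoped that it could be approached through a characterization of Scherk's surfaces by their area growth, which was recently obtained by Bi~\cite{bi}. Bi's theorem identifies each neck. It does not compare necks at different places and scales, and this comparison is our task.

\begin{theorem}[Informal statement]
Below density three, the only singularities of a limit of minimal surfaces in $\R^3$ are self-intersections and branch points.
\end{theorem}

See Theorem~\ref{thm:main} for the precise formulation, and Corollary~\ref{cor:isolated} for isolated singularities. We do not settle the Isolated Singularities Conjecture at higher density or in curved ambient spaces.

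\medskip

The proof can be pictured as follows. Near a point of density two, the surface consists of two sheets at a distance $2v$ from each other, joined by necks. A neck is balanced only if the gradient of $v$ around it vanishes on average. So the necks line up along \emph{creases}, across which $v$ looks like
\[
	c+\beta\,|y_1|.
\]
A crease is a Scherk tower, possibly with a small angle, and $c$ measures the size of its handles. Balancing in the direction of the crease forces $c$ to be constant, even when the slope $\beta$ varies. We show that the two sheets have a finite order of contact, so that the creases run radially into the singular point. There $c$ tends to zero. Hence $c=0$, and there are no necks at all.

Several ingredients are borrowed. Measuring the sheets from a centre surface goes back to Almgren~\cite{almgren}, and exact minimal graphs are used for this purpose in~\cite{BDF}. That necks carry no traceless stress follows from a theorem of Delort on vortex sheets~\cite{delort,EM}. In the related one-phase problem, the order of vanishing is controlled by a frequency formula~\cite{KW}; we use Carleman weights instead. The choice of an extremal ball in Section~\ref{sec:crease} follows Simon's scaling method~\cite{simon}.

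\medskip

The paper is organized as follows. Section~\ref{sec:first} lists the blow-up limits at a point of density two and defines the thickness. The main result is stated in Section~\ref{sec:main}, with corollaries and examples. Section~\ref{sec:double} studies varifolds close to a double plane. In Section~\ref{sec:order} we prove that the order of contact is finite. The balancing along creases is established in Section~\ref{sec:crease}, which concludes the proof. A covering argument is deferred to the Appendix.

\section{First look at points of density two}\label{sec:first}

\subsection{Varifolds}

Let $V$ be an integral $2$-varifold in an open subset of $\R^3$, with area measure $\|V\|$ and unit normal $\pm\nu$. We write $p\in V$ for points of its support. Integrals are taken with respect to $\|V\|$ unless another measure is shown. The first variation is $V'(X)=\int\dv_VX$, and $V$ is \emph{stationary} if it vanishes for all compactly supported vector fields $X$. In this case, for any $C^2$ function $u$,
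\begin{equation}\label{eq:mean}
	\Big[\frac1{r^2}\int_{B_r}u\Big]_{r_1}^{r_2}
	=\int_{B_{r_2}\setminus B_{r_1}}u\,\frac{\langle x,\nu\rangle^2}{|x|^4}
	+\int_{r_1}^{r_2}\frac{dr}{2r^3}\int_{B_r}(r^2-|x|^2)\,\dv_V\nabla u .
\end{equation}
For $u=1$, this is the monotonicity of $\Theta(p,r)=\|V\|(B_r(p))/\pi r^2$. The limit $\Theta(p)$ as $r\to0$ is the \emph{density}.

We call $V$ \emph{cyclic} if the chain obtained by reducing its multiplicities modulo $2$ has no boundary. Properly immersed surfaces without boundary are cyclic. By Allard~\cite{allard} and White~\cite{white}, a sequence of stationary integral cyclic varifolds with locally bounded area subconverges to a varifold of the same kind. The convergence is smooth near points where the limit has density one.

\subsection{Blow-up limits}

\begin{theorem}[Bi {\cite[Theorem 1.1]{bi}}]\label{thm:bi}
A connected, properly embedded minimal surface without boundary in $\R^3$, with density two at infinity, is a catenoid or a singly periodic Scherk surface.
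\end{theorem}

\begin{lemma}\label{lem:limits}
Let $V\ne0$ be a stationary integral cyclic varifold in $\R^3$.
\begin{enumerate}
	\item If $V$ is a cone with $\Theta(0)<3$, it is a plane or a sum of two planes.
	\item If $\Theta(0,r)\le2$ for all $r$, it is a plane, a sum of two planes, a catenoid or a Scherk surface.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The link is a finite geodesic net~\cite{AA}. The degree of a vertex, counted with multiplicity, is even and at most $2\Theta(0)<6$. Four unit vectors with zero sum in a plane form two opposite pairs. So the net is a sum of great circles.

(2) By (1), the density is $1$ or $2$ at every point. If it is $2$ somewhere, $V$ is a cone by monotonicity. Otherwise $V$ is a smooth properly embedded surface. Its components have integer densities at infinity by (1), and those of density one are planes. Theorem~\ref{thm:bi} covers the remaining case.
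\end{proof}

\begin{assumption}
Except in Section~\ref{sec:main}, $V$ is from now on a fixed stationary integral cyclic varifold in a neighborhood of the origin, with $\Theta(0)=2$.
\end{assumption}

A \emph{blow-up sequence} consists of rotated copies of $(V-p_k)/r_k$, where $p_k\to0$ and $r_k\to0$. By monotonicity, its limits satisfy Lemma~\ref{lem:limits}(2). We omit the index $k$, write $V$ for the terms of the sequence, and pass to subsequences freely. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $k$, and $A\approx B$ means $A\lesssim B\lesssim A$. Statements proved for all blow-up sequences are also used in their uniform form, which follows by contradiction.

\subsection{Thickness}

\begin{definition}
The \emph{thickness} at $p\in V$ is $\lambda(p)=\inf\{r:\Theta(p,r)\ge3/2\}$.
\end{definition}

Near the origin, $\lambda(p)\le8|p|$, and $\lambda$ vanishes exactly at the points of density two. Two parallel planes at distance $2v$ have thickness $2\sqrt2\,v$. A limit of $(V-p)/\lambda(p)$ has $\Theta(0,1)=3/2$, hence density two at infinity. Consequently, for every $\eta>0$ there is $K$ such that
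\begin{equation}\label{eq:drop}
	|\Theta(p,r)-2|\le\eta\qquad\text{if $r> K\lambda(p)$, and $p$ and $r$ are small.}
\end{equation}

\section{Main result}\label{sec:main}

\subsection{Statement and consequences}

\begin{theorem}\label{thm:main}
Let $V$ be a stationary integral cyclic $2$-varifold in an open subset of $\R^3$, and let $p\in V$ have density less than $3$. Then, in a neighborhood of $p$, $V$ is one of the following:
\begin{enumerate}
	\item a smooth embedded minimal disk;
	\item the sum of two such disks through $p$, possibly equal;
	\item a minimal disk with a single branch point, of order one, at $p$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In a flat $3$-manifold, any varifold limit of properly immersed minimal surfaces without boundary is a branched minimal immersion on the open set where its density is less than $3$.
\end{corollary}

No bound on the genus or the index is required.

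\begin{corollary}\label{cor:isolated}
Let $M$ be a properly embedded minimal surface without boundary in $B_1\setminus\{0\}\subset\R^3$. If $\liminf_{r\to0}\operatorname{Area}(M\cap B_r)/\pi r^2<3$, then the closure of $M$ in $B_1$ is a smooth embedded minimal surface.
\end{corollary}

\begin{proof}
There are radii $r\to0$ for which the length of $M\cap\partial B_r$ tends to $0$. So $M$ is stationary and cyclic in $B_1$, and $\Theta(0)<3$. In cases (2) and (3) of Theorem~\ref{thm:main}, points of density two accumulate at the origin, by the local structure of intersections and branch points of minimal surfaces in $\R^3$. This is impossible for $M$.
\end{proof}

\subsection{Examples}

\begin{example}
The bound $3$ in Theorem~\ref{thm:main} is sharp, even for limits of embedded surfaces. There is a saddle tower whose six wings form three parallel pairs \cite{karcher}, \cite[\S5.3.1]{CT}. It blows down to three half-planes of multiplicity two. This varifold has density $3$ along its axis, and is not a branched immersion.
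\end{example}

\begin{example}
The same half-planes with multiplicity one show that the theorem fails without cyclicity.
\end{example}

\section{Closer look at double planes}\label{sec:double}

In this section, $V$ is a blow-up sequence converging to the horizontal plane with multiplicity two.

\subsection{Frames}

A \emph{frame} is a sequence of minimal graphs $x_3=f(x_1,x_2)$ over a fixed disk $D$, with $f\to0$. The level sets of $t=x_3-f$ are minimal. We call them \emph{leaves}, and their orthogonal trajectories \emph{fibers}. Let $y=y_1+\ii y_2$ be an isothermal coordinate on the leaf $t=0$, converging to $x_1+\ii x_2$, and extended to be constant on fibers. The Euclidean metric becomes $\omega^2dt^2+g_t$. As the leaves are minimal, the area form $dA$ of $g_t$ is independent of $t$. The Jacobi operator of the leaf is
\[
	\cL u=\dv(b\nabla u),\qquad b=\omega^2|_{t=0},
\]
where the derivatives are flat in $y$. Note that $b\to1$ smoothly.

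We say that $V$ has \emph{height} $\delta$ if $|t|\le\delta$ on the part of $V$ over $D$ near the plane. We assume this with $0<\delta\to0$, and put
\[
	L=\log(1/\delta),\qquad \eps=\delta/L,\qquad \heps=\delta/L^{3/4}.
\]
All estimates are interior: they hold over any fixed smaller disk. An integral on $V$ over a set in the $y$-plane is taken over the corresponding fibers.

Write $\nu=\nu_0\,\omega\nabla t+\nu'$ with $\nu'$ tangent to the leaves, and set
\[
	e=|\nu'|^2,\qquad P_j=\langle\nabla^Vt,\partial_j\rangle,\qquad \sigma=\frac{dy}{dA}\,\|V\|.
\]
On a graph $t=u(y)$ we have $P=(1-e)\nabla u$. The measure $|\nu_0|\sigma$ projects to $n(y)\,dy$, where $n$ counts the points of $V$ in a fiber with multiplicity. For a vector field $X=Y(y)+Z(y,t)\partial_t$,
\begin{equation}\label{eq:div}
	\dv_VX=\dv_{dA}Y+e\,(\partial_tZ+X\log\omega)-\omega\nu_0\,d_yZ(\nu')-\tfrac12\dot g(\nu',\nu'),
\end{equation}
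where $\dot g$ is the derivative of $g_t$ along $X$. The choice $Y=0$, $Z=\varphi(y)^2t$ gives $\int e\lesssim\delta^2$. We prove in the Appendix that
\begin{equation}\label{eq:mult}
	\int_B|n-2|\,dy\lesssim\int_{B'}e^2
\end{equation}
for any disk $B$ and its $C\delta$-neighborhood $B'$. In particular, $\lambda\lesssim\delta$. Let
\[
	\cI_X(P)=b\,P\cdot\nabla_yZ+b|P|^2\partial_tZ+\tfrac12|P|^2\dv(bY)-b\,DY(P,P).
\]
By \eqref{eq:div} and \eqref{eq:mult}, after projection to $B$,
\begin{equation}\label{eq:variation}
	\dv_VX\,\|V\|=2\dv_{dA}Y\,dA+\cI_X(P)\,\sigma+\text{error},
\end{equation}
where the mass of the error is at most a constant times
\[
	(\|Y\|_{C^1}+\|\partial_tZ\|_\infty)\Big(\int_{B'}e^2+\delta^3\Big)+(\|Z\|_\infty+\|\nabla_yZ\|_\infty)\,\delta^2 .
\]

\subsection{The mean height}

Let $\bar t$ be the projection of the measure $\frac12t\sigma$. Stationarity for the field $t\,(dy/dA)\,Y$ gives
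\begin{equation}\label{eq:parts}
	\int P\cdot Y\,d\sigma=-2\langle\bar t,\dv Y\rangle+O(\delta^3\|Y\|_{C^1}).
\end{equation}
Combining this with \eqref{eq:variation} for $X=\psi(y)\partial_t$, we obtain
\[
	|\langle\bar t,\cL\psi\rangle|\lesssim\delta^2\|\psi\|_{C^1}+\delta^3\|\psi\|_{C^2}.
\]
Let $G$ be the Green operator of $-\cL$, and $\chi$ a cutoff function. Where $\chi=1$, the function $m(y)=\langle\bar t,[\cL,\chi]G(\cdot,y)\rangle$ satisfies $\cL m=0$ and $|m|\lesssim\delta$. We call it the \emph{mean height}. Taking $\psi=\chi G\varphi$ gives
\begin{equation}\label{eq:weak}
	|\langle\bar t-m,\varphi\rangle|\lesssim\delta^2\|G\varphi\|_{C^1}+\delta^3\|G\varphi\|_{C^2}\lesssim\delta^2\|\varphi\|_{C^1}.
\end{equation}

\begin{remark}\label{rmk:correct}
We often use the following consequence of the Implicit Function Theorem. Over a smooth domain, a graph with bounded derivatives whose mean curvature has $C^1$ norm $\kappa\to0$ lies within $O(\kappa)$ of a minimal graph. For instance, $\{t=m\}$ lies within $O(\delta^2)$ of a minimal graph. In the frame given by that graph, \eqref{eq:weak} holds with $m=0$. We call such a frame \emph{centred}.
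\end{remark}

\subsection{The two sheets}

Put $\tau=t-m(y)$. The next result says that the necks are smaller than the height by a factor $L$.

\begin{proposition}\label{prop:sheets}
On $V$ we have:
\begin{enumerate}
	\item $|\tau|\lesssim\lambda+\eps$ and $\lambda=2\sqrt2\,|\tau|+o(\delta)$;
	\item $e\lesssim\eps/|\tau|$;
	\item if $|\tau(p)|/\eps\to\infty$, the fiber of $p$ meets $V$ in exactly two points, both of density one, and $\tau=-(1+o(1))\,\tau(p)$ at the other point.
\end{enumerate}
\end{proposition}

\begin{proof}
Take Euclidean coordinates centred at $p\in V$, with the $x_3$-axis normal to the leaf. Let $R=\delta^{3/4}$. Then $|x_3|\lesssim\delta$ on $V\cap B_{4R}$.

\emph{Tilt.} We claim that
\begin{equation}\label{eq:tilt}
	\int_{B_\rho}|\nabla^Vx_3|^2\lesssim\eps\rho\qquad\text{for }\rho\le R.
\end{equation}
For $\rho\ge\delta^{7/8}$, Caccioppoli's inequality gives the better bound $\delta^2$. For smaller $\rho$, let $\Psi\ge0$ be convex, with $\Psi(0)=0$, $\Psi''=1$ on $[-\rho,\rho]$, and $|\Psi'|\le2\rho$. Apply \eqref{eq:mean} to $\Psi(x_3)$ between the radii $2\rho$ and $R$. The left side is at most $C\rho\delta$, while the right side is at least $L/C$ times the integral in \eqref{eq:tilt}.

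\emph{Height.} Let $H(\rho)=\sup_{V\cap B_\rho}|x_3|$ and $\lambda_*=\max(\lambda(p),\eps)$. Apply \eqref{eq:mean} to $x_3^2$ between $K\lambda_*$ and $2\rho$, with $K$ as in \eqref{eq:drop} for a small $\eta$. Together with \eqref{eq:tilt} and the mean value inequality, this gives
\[
	H(\rho)^2\le C(\lambda_*^2+\eps\rho)+\tfrac14H(2\rho)^2.
\]
Since $H(R)^2\lesssim\eps R$, iteration yields
\begin{equation}\label{eq:height}
	H(\rho)^2\lesssim\lambda_*^2+\eps\rho\qquad\text{for }\rho\le R.
\end{equation}

\emph{Centre.} We have $|\langle x,\nu\rangle|\le|x_3|+|x||\nabla^Vx_3|$. Summing \eqref{eq:tilt} and \eqref{eq:height} over dyadic shells, we see from \eqref{eq:mean} that $\rho^{-2}\int_{B_\rho}x_3$ varies by $O(\lambda_*^{3/2}r^{-1/2})$ on $[r,R]$, for $r\ge\lambda_*$. A smooth average over $\rho\in[R/2,R]$ replaces the ball by a bump function $\varphi$ of width $R$ and unit integral on the plane. Up to errors $O(\delta^{5/4})$, we may replace $x_3$ by $\omega(p)(t-t(p))$ and regard $\varphi$ as a function of $y$. Then \eqref{eq:mult} and \eqref{eq:weak} apply, with $\|G\varphi\|_{C^j}\lesssim R^{-j}$ for $j=1,2$, and give
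\begin{equation}\label{eq:centre}
	\frac1{\pi r^2}\int_{B_r}x_3=-2\omega(p)\tau(p)+O\big(\lambda_*^{3/2}r^{-1/2}+\delta^{5/4}\big).
\end{equation}

With $r=\lambda_*$, this shows that $|\tau(p)|\lesssim\lambda_*$. Assume now that $\lambda(p)/\eps\to\infty$, and rescale by $\lambda(p)$. By \eqref{eq:tilt}, the limit consists of two horizontal planes at distance $1/\sqrt2$. The convergence is smooth, so \eqref{eq:tilt} and interior estimates give $e(p)\lesssim\eps/\lambda(p)$. By \eqref{eq:centre} with $r/\lambda(p)$ large, $\lambda(p)=(2\sqrt2+o(1))|\tau(p)|$, and $\tau$ has asymptotically opposite values on the two sheets. By \eqref{eq:height}, the fiber contains no further point. All assertions follow, as they are trivial when $\lambda(p)\lesssim\eps$.
\end{proof}

So the parts $\pm\tau>\heps$ of $V$ are smooth graphs $\pm\tau=v^\pm(y)$, on which $e\lesssim L^{-1/4}$. We extend $v^\pm$ by the value $\heps$ to Lipschitz functions on the disk. For a function $u$ and a compactly supported field $Y$, put
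\[
	I(u;Y)=\int\cI_Y(\nabla u)\,dy .
\]
If $u$ is smooth, this equals $\int\cL u\;(Y\cdot\nabla u)\,dy$.

\begin{lemma}\label{lem:estimates}
Let $B\Subset B'$ be disks.
\begin{enumerate}
	\item $\int e^2\lesssim\delta^2(\log L)/L$.
	\item $\cL v^\pm=\mu^\pm+\dv F+F_0$, where $|F|+|F_0|\lesssim e+\delta^2$ and $\mu^\pm\ge0$ is carried by $\{v^\pm=\heps\}$. The measure $\mu=\mu^++\mu^-$ has mass $O(\delta)$.
	\item $\int_{B,\,|\tau|\le\heps}|\nabla^V\tau|^2\lesssim\heps\,\mu(B')+\heps^2$.
	\item If $Y$ is supported in $B$, then
	\[
		|I(v^+;Y)+I(v^-;Y)|\lesssim\|Y\|_{C^3}\Big(\int_{B'}e^2+\heps\,\mu(B')+\heps^2\Big).
	\]
\end{enumerate}
The constants in (3) and (4) are polynomial in $1/\operatorname{dist}(B,\partial B')$.
\end{lemma}

\begin{proof}
By \eqref{eq:div} and $\cL m=0$, we have $\dv_V(b\nabla\tau)=O(e+\delta^2)$, where $\nabla$ is here the gradient in $\R^3$. So for a cutoff function $\varphi(y)$ and a convex $\Psi$ with $|\Psi'|\le1$,
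\begin{equation}\label{eq:convex}
	\int\varphi\,b\,\Psi''(\tau)|\nabla^V\tau|^2=\int\Psi(\tau)\dv_V(b\nabla\varphi)+O(\delta^2).
\end{equation}
Taking $\Psi''=1/s$ on $[-s,s]$ shows that $\int_{|\tau|\le s}|\nabla^V\tau|^2\lesssim s\delta$. Since $e\lesssim|\nabla^V\tau|^2+\delta^2$ and $e\lesssim\min(1,\eps/|\tau|)$, summation over dyadic $s\in[\eps,C\delta]$ proves (1).

Statement (2) is the equation for $\tau$ written on the graphs, $\mu^\pm$ being the flux of $\pm b\nabla^V\tau$ through the level $\pm\tau=\heps$. Thus the right side of \eqref{eq:convex} is $\int\varphi\,d\mu+O(\delta^2)$ for $\Psi=\max(|\tau|,\heps)$. This function differs by $O(\heps)$ from one with $\Psi''=1/\heps$ on $[-\heps,\heps]$, which proves (3).

For (4), write $P=\nabla m+Q$ in \eqref{eq:variation}. The terms quadratic in $\nabla m$ contribute $2I(m;Y)=0$, up to $O(\delta^4)$. The mixed terms are $O(\delta^3)$ by \eqref{eq:parts} and \eqref{eq:weak}. On the graphs, $Q\otimes Q\,d\sigma$ differs from $\nabla v^\pm\otimes\nabla v^\pm\,dy$ by $O(e^2+\delta^2e)$. Elsewhere $|Q|\lesssim|\nabla^V\tau|+\delta e$, and we use~(3).
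\end{proof}

\subsection{The linear limit}

We need Delort's theorem~\cite{delort,EM}: if subharmonic functions $u_k$ on a planar domain converge to $u$ weakly in $H^1$, then $(\partial_1u_k-\ii\partial_2u_k)^2$ converges to $(\partial_1u-\ii\partial_2u)^2$ as a distribution.

\begin{proposition}\label{prop:limit}
The functions $m/\delta$ converge to a harmonic function $m_\infty$, and $v^\pm/\delta$ converge weakly in $H^1$ to a common subharmonic function $v\ge0$. Moreover:
\begin{enumerate}
	\item $q=(\partial_1v-\ii\partial_2v)^2$ is holomorphic;
	\item $\sup_B\lambda/\delta\to2\sqrt2\,\sup_Bv$ for every disk $B\Subset D$;
	\item the projections of $P\sigma/\delta$ are bounded, and those of $P\otimes P\,\sigma/\delta^2$ converge to
	\[
		2(\nabla m_\infty\otimes\nabla m_\infty+\nabla v\otimes\nabla v)\,dy+v\,\Delta v\cdot\operatorname{Id}.
	\]
\end{enumerate}
\end{proposition}

\begin{proof}
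The limits of $v^\pm/\delta$ agree by Proposition~\ref{prop:sheets}(3). By Lemma~\ref{lem:estimates}(1) and (2), $v^\pm/\delta$ becomes subharmonic after a correction that tends to $0$ in $H^1$. So Delort's theorem applies, and Lemma~\ref{lem:estimates}(4) gives $\bar\partial q=0$. In particular, $v$ is locally Lipschitz.

The functions $v^\pm$ are subsolutions of uniformly elliptic equations with right side $O(|\nabla v^\pm|^2+\delta^2)$. By the local maximum principle, $v^\pm/\delta\le v+o(1)$ locally uniformly. Now (2) follows from Proposition~\ref{prop:sheets}(1).

In (3), the mixed terms and the region $|\tau|\le\heps$ are negligible, as in the previous proof. The traceless part is given by Delort's theorem. For the trace, test the equation of $v^\pm$ with $\varphi v^\pm$. As $v^\pm=\heps=o(\delta)$ on the support of $\mu^\pm$,
\[
	\delta^{-2}\int\varphi|\nabla v^\pm|^2dy\to-\int v\nabla v\cdot\nabla\varphi\,dy=\int\varphi\,(|\nabla v|^2dy+v\,\Delta v).\qedhere
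\]
\end{proof}

\begin{remark}\label{rmk:crease}
Where $q\ne0$, we have locally $\nabla v=\pm\nabla h$ with $h$ harmonic. So $v$ is a function of $h$ with slope $\pm1$, and this function is convex because $v$ is subharmonic. Hence $v$ is either harmonic or of the form $c+|h-h_0|$.
\end{remark}

\subsection{Balancing of necks}

Necks of total flux $o(\delta)$ are invisible in the limit $v$. We now exclude them where $\nabla v$ would exert a force on them.

\begin{proposition}\label{prop:noneck}
Assume that $v$ is positive and harmonic near $y_0$, and that $\nabla v(y_0)\ne0$. Then, over a fixed neighborhood of $y_0$, $V$ consists of two disjoint smooth graphs.
\end{proposition}

\begin{proof}
We may assume that $v$ and $\partial_1v$ are positive on the closed disk of radius $2$ about $y_0$. Let $D_j$ be the concentric disk of radius $1+2^{-j}$. We divide $v^\pm$ and $\mu^\pm$ by $\delta$, and set
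\[
	E_j=\delta^{-2}\int_{D_j}e^2,\qquad a_j=\mu(D_j)+L^{1/8}E_j+L^{-2}.
\]
Then $a_0\to0$. In this proof, the constants in $\lesssim$ and $O(\cdot)$ are of the form $C^{j+1}$.

On $D_j$, write $v^\pm=v_0+w$ and $w=w_1+w_2$, where $w_1,w_2\in H^1_0(D_j)$, $\cL v_0=0$ and $\cL w_1=\mu^\pm$. Since $|w|\le C$, Lemma~\ref{lem:estimates}(2) gives
\begin{equation}\label{eq:w}
	\|\nabla w_2\|_2^2\lesssim L^{-1/8}a_j,\qquad\|\nabla w\|_2^2+\|\nabla w_1\|_2^2\lesssim a_j .
\end{equation}
On the graphs over $D_{j+1}$ we have $e^2\lesssim\delta^4+L^{-1/4}\delta^2|\nabla w|^2$. Off the graphs, $e^2\lesssim\delta^4+|\nabla^V\tau|^2$. So Lemma~\ref{lem:estimates}(3) gives
\begin{equation}\label{eq:E}
	E_{j+1}\lesssim L^{-1/4}a_j+L^{-3/2}.
\end{equation}

Let $Y=\varphi\,\partial_1$, where $\varphi\ge0$ is a cutoff function for $D_{j+1}\Subset D_j$. Since $v_0$ is a solution, \eqref{eq:w} gives
\[
	I(v^\pm;Y)=\int\varphi\,\partial_1v_0\,d\mu^\pm+I(w_1;Y)+O(L^{-1/16}a_j).
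\]
Let $G$ be the Green function of $-\cL$ on $D_j$. Then $\sqrt{b(y)b(y')}\,G(y,y')$ is the Green function of the Laplacian with a small smooth potential. So it differs from $-\frac1{2\pi}\log|y-y'|$ by a $C^1$ function. The kernel $(Y(y)-Y(y'))\cdot(y-y')/|y-y'|^2$ is bounded. Mollifying $\mu^\pm$ and symmetrizing the double integral, we find
\[
	I(w_1;Y)=-\frac12\int w_1\,\varphi\,\partial_1\log b\;d\mu^\pm+O(a_j^2).
\]
Substitute $w_1=w-w_2$ in the integral. The contribution of $w$ is $o(1)\int\varphi\,d\mu^\pm$, uniformly in $j$. That of $w_2$ is $O(\|\nabla w_1\|_2\|\nabla w_2\|_2)$, because $\mu^\pm=\cL w_1$.

Suppose that $\partial_1v_0\ge1/C$ on the support of $\varphi$. Then Lemma~\ref{lem:estimates}(4) bounds $\mu(D_{j+1})$, and with \eqref{eq:E} we obtain
\begin{equation}\label{eq:iterate}
	a_{j+1}\lesssim a_j^2+L^{-1/16}a_j+L^{-11/8}.
\end{equation}
The supposition holds for $j=0$. By \eqref{eq:w}, $\nabla v_0$ changes by $O(a_j^{1/2})$ from one step to the next. So it holds as long as $\sum C^ja_j^{1/2}$ is small.

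By \eqref{eq:iterate}, $a_j$ first decreases doubly exponentially, and falls below $L^{-1/16}$ after $O(\log\log L)$ steps. Each further step gains a factor $L^{-1/16+o(1)}$, until $a_j\le L^{-4/3}$. The sum above stays small throughout.

At the last step, $\|\nabla w\|_2^2\le L^{-5/4}$. The averages of $w$ on disks of radius $\delta^2$ are at most $C\sqrt L\,\|\nabla w\|_2=o(1)$, and $w$ has Lipschitz constant at most $C/\delta$ in the interior. So $w\to0$ uniformly near $y_0$, and $v^\pm\ge1/C$ there. We conclude by Proposition~\ref{prop:sheets}(3).
\end{proof}

\subsection{Existence of frames}

\begin{lemma}\label{lem:frame}
Assume that $\lambda\le\delta\to0$ on $V\cap B_1$. Over every smaller disk, there is a frame in which $V$ has height $O(\delta)$.
\end{lemma}

\begin{proof}
Let $w(\rho)$ be the least width of a slab containing $V\cap B_\rho(p)$, where $p\in V$. Assume that $w(\rho)/\rho$ is small, and that $\rho\ge K\delta$ with $K$ large. By Proposition~\ref{prop:sheets}(1) in a planar frame, $V\cap B_{\rho/2}(p)$ lies within $C\delta+o(w(\rho))$ of a harmonic graph of size $O(w(\rho))$. So for a small fixed $\theta$,
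\[
	w(\theta\rho)\le\theta^{3/2}w(\rho)+C\delta .
\]
By iteration, the slabs remain thin and nearly horizontal down to the scale $K\delta$. Hence $V$ meets each vertical line in a set of diameter at most $C\delta$.

The top of this set is an upper semicontinuous function of the line, and the bottom is lower semicontinuous. By the insertion theorem for semicontinuous functions, there is a continuous function on the boundary circle of our disk whose graph passes within $C\delta$ of every point of $V$ over that circle. Let $f$ solve the minimal surface equation with these boundary values. The maximum principle~\cite{SW}, applied to vertical translates of the graph of $f$, gives $|x_3-f|\le C\delta$ on $V$.
\end{proof}

\section{Order of contact}\label{sec:order}

Let $\Lambda(r)=\sup_{V\cap B_r}\lambda$ and $\alpha(r)=\Lambda(r)/r\le8$. If $\Lambda(r)=0$ for some $r$, Allard's theorem applies to $\frac12V$, and $V$ is a smooth disk of multiplicity two. So we assume that $\Lambda>0$.

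Let $r\to0$. If $\alpha(r)\to0$, then $V/r$ converges to a double plane. We call this the \emph{flat case}. Otherwise $V/r$ converges to two crossing planes, and we speak of the \emph{transversal case}. In that case, $(y,t)$ denote Euclidean coordinates in which $t=0$ bisects the acute angle.

\begin{proposition}\label{prop:order}
There is $a\in\frac12\Z$, $a\ge1$, such that
\begin{equation}\label{eq:order}
	(r'/r)^{a+1/4}\lesssim\Lambda(r')/\Lambda(r)\lesssim(r'/r)^{a-1/4}\qquad\text{for small }r'<r.
\end{equation}
Let $r\to0$ and $\alpha=\alpha(r)$. In a suitable frame, $V/r$ is locally within Hausdorff distance $o(\alpha)$ of $\{|t|=\alpha|h(y)|\}$, where $h=\im(\gamma y^a)$ and $|\gamma|\approx1$. Away from the rays where $h=0$, it consists of two smooth graphs.
\end{proposition}

We call these rays the \emph{creases}.

\subsection{A dichotomy}

\begin{lemma}\label{lem:three}
For each positive $N\in\frac14+\frac12\Z$, either $\Lambda(r')/\Lambda(r)\lesssim(r'/r)^N$ for all small $r'<r$, or $\Lambda(r')/\Lambda(r)\gtrsim(r'/r)^N$ for all small $r'<r$.
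\end{lemma}

\begin{proof}
Let $\Lambda_N(r)=r^{-N}\Lambda(r)$. We claim that, for some small $\theta$ and all small $r$,
\begin{equation}\label{eq:three}
	\Lambda_N(\theta r)\le\tfrac12\max\big(\Lambda_N(r),\Lambda_N(\theta^2r)\big).
\end{equation}
In the transversal case, $\Lambda$ is linear in the limit, and the claim is clear. In the flat case, apply Lemma~\ref{lem:frame} and Proposition~\ref{prop:limit} to $V/r$. Write $q=\sum q_ny^n$ and
\[
	S(\rho)=\max\big(v(0),\ \max_n|q_n|^{1/2}\rho^{1+n/2}\big).
\]
Since $|q|=|\nabla v|^2$, the inequalities of Caccioppoli and Cauchy give $S(\rho/2)\lesssim\sup_{|y|<\rho}v\lesssim S(2\rho)$. Every exponent in $S$ differs from $N$ by at least $1/4$. So \eqref{eq:three} holds in the limit with the factor $C_N\theta^{1/4}$ in place of $\frac12$, which proves the claim.

By \eqref{eq:three}, the sequence $\Lambda_N(\theta^j)$ is eventually monotone. The lemma follows because $\Lambda$ is monotone.
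\end{proof}

\subsection{The order is finite}

This is where the factor $L$ in Lemma~\ref{lem:estimates}(1) is needed.

\begin{lemma}\label{lem:finite}
It is impossible that $\Lambda(r)=O(r^N)$ for every $N$.
\end{lemma}

\begin{proof}
Assume the contrary. The graphs given by Lemma~\ref{lem:frame} at the scales $r$ and $r/2$ differ by $O(\Lambda(r))$. So their curvatures are bounded, and their tangent planes make angles $O(r)$ with a fixed plane through the origin.

\emph{Choice of a point.} Put $s=-\log|x|$ and $N_j=2^j+\frac14$. For a weight $\phi=s$ or $\phi=s-\log s$, choose $p_j\in V$ in a small fixed ball, where $\lambda\exp(N_j\phi)$ is at least half of its supremum. Then $\phi_j=\phi(p_j)\to\infty$, because $\Lambda>0$. The defining property of $p_{j-1}$, tested at $p_j$, gives
\begin{equation}\label{eq:legendre}
	-\log\lambda(p_j)\ge N_{j-1}(\phi_j-\phi_{j-1}).
\end{equation}
We write $p=p_j$, $N=N_j$ and $r=|p|$, and distinguish two cases.

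\emph{Case 1: for $\phi=s$, we have $\phi_j-\phi_{j-1}\ge j^2$ for infinitely many $j$.} We keep these $j$, rescale about the origin by $r$, and put $J=N$. Note that $Nr\to0$.

\emph{Case 2: otherwise.} Then $s(p_j)\lesssim j^3$, so $\lambda\le2\exp(-N_{j+1}(s-Cj^3))$ on $V$. We switch to $\phi=s-\log s$. By this inequality, the new points also satisfy $s(p_j)\lesssim j^3$. We keep the infinitely many $j$ with $\phi_j-\phi_{j-1}\ge j^{-2}$. We rescale about $p$ by $r\,s(p)/\sqrt N$, and put $J=s(p)\sqrt N$.

Let $\delta$ be the rescaled thickness at $p$, $L=\log(1/\delta)$, and $\Phi=N(\phi(p)-\phi)$. In both cases, \eqref{eq:legendre} gives
\begin{equation}\label{eq:J}
	J(\log L)/L\to0,
\end{equation}
and the rescaled thickness satisfies $\lambda\le2\delta\exp\Phi$. This is at most $\delta^{1-o(1)}$ on any fixed ball. So over any fixed disk, we have a centred frame of height $\delta^{1-o(1)}$.

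\emph{The weight.} In Case 1, use the isothermal coordinate $w=\log y$. Since $Nr\to0$, we have $2\Phi=2N\re w+o(1)$. As $2N\in\frac12+\Z$, this reads
\begin{equation}\label{eq:weight}
	\exp(2\Phi)=(1+o(1))\,|\Gamma(w)|\,\Gamma_0(w),
\end{equation}
where $\Gamma$ is holomorphic without zeros on the cylinder, and $\Gamma_0=\exp(\frac12\re w)$.

In Case 2, we first check that the frame is nearly radial. Before rescaling, let $\Lambda_p(\rho)=\sup_{B_\rho(p)}\lambda$ for $r/N\le\rho\le r$. We have $\lambda\le2\lambda(p)$ in $B_r$. Suppose that $V\cap B_\rho(p)$ is close to a nearly radial double plane, and that $\lambda(p)=o(\Lambda_p(\rho))$. Then the limit $v$ at this scale vanishes on an open set, hence everywhere. Thus
\[
	\Lambda_p(\rho/2)\le\tfrac18\Lambda_p(\rho)+C\lambda(p).
\]
Starting from $\rho=r$, induction shows that the frames tilt by $O(r)$ in total. So $|\langle x,\nu\rangle|\lesssim r^2$ on our leaf. On a minimal surface, $\Delta s=-2\langle x,\nu\rangle^2/|x|^4$. Hence $\Delta\phi=(1+o(1))/(rs)^2$ on the leaf. After rescaling, $\Delta\Phi\to-1$ in the coordinate $w=y$. So \eqref{eq:weight} holds again, with $\Gamma_0=\exp(-|w|^2/2)$.

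\emph{Local heights.} In both cases $|\nabla_w\Phi|\approx J$. On a disk of radius $1/J$ in $w$, Lemma~\ref{lem:frame} places $V$ within $O(\delta\exp\Phi)$ of a minimal graph $t=u$. By \eqref{eq:weak} in the centred frame, the averages of $u$ against bump functions at this scale are $O(\delta\exp\Phi)$. By elliptic regularity, so is $u$. Hence $|t|\lesssim\delta\exp\Phi$ on $V$.

\emph{Conclusion.} Let $\tilde q$ be the projection of $b(P_1-\ii P_2)^2\sigma$, computed in the coordinate $w$, and mollified radially at the scale $1/J$. We apply \eqref{eq:variation} and Lemma~\ref{lem:estimates}(1) on disks of that size. They give
\[
	|\tilde q|\lesssim J^2\delta^2\exp(2\Phi),\qquad
	|\bar\partial\tilde q|\lesssim\Big(\frac{J\log L}L+\sup|\nabla b|\Big)J^2\delta^2\exp(2\Phi).
\]
By \eqref{eq:J}, the functions $\tilde q/(J^2\delta^2\Gamma)$ converge locally uniformly to a holomorphic function $q_\infty$ with $|q_\infty|\lesssim\Gamma_0$. Exhausting by larger disks, we obtain $q_\infty$ on the whole cylinder in Case 1, and on $\C$ in Case 2. Either way, $q_\infty=0$.

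On the other hand, apply Proposition~\ref{prop:limit} about $p$ at the scale $1/J$. The limit has $m_\infty=0$ and $v(0)>0$, and $v$ is bounded by the exponential of a nonconstant affine function. So $v$ is not constant, and $q\ne0$. Hence $|\tilde q|\gtrsim J^2\delta^2$ at points within $O(1/J)$ of $p$. This contradicts $q_\infty=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
The first alternative of Lemma~\ref{lem:three} holds for $N=3/4$, since $\Lambda(r)\le8r$. It fails for some $N$ by Lemma~\ref{lem:finite}. This gives \eqref{eq:order}.

The transversal case is clear, and it forces $a=1$. In the flat case, take centred frames over larger and larger disks. By \eqref{eq:order}, $v(0)=0$ and $q$ is a nonzero multiple of $y^{2a-2}$. By Remark~\ref{rmk:crease}, $v=|h|$. We conclude by Propositions~\ref{prop:limit} and~\ref{prop:noneck}. Near the creases, we also use that the holes in the projection of $V$ have radius $o(\alpha)$, by \eqref{eq:mult}.
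\end{proof}

\section{Balancing along creases}\label{sec:crease}

The necks along a crease might be smaller than any power of $\alpha$. So we now compare $V$ with exact solutions.

\begin{definition}
For $p\in V$, let $\cD(p,\rho)$ be the infimum of the numbers $d$ with the following property. There is a union $S$ of two minimal graphs of slope at most $2$, over a common disk of radius $\rho$ centred at $p$, such that $V\cap B_\rho(p)$ lies within $d$ of $S$, and $S\cap B_\rho(p)$ lies within $d$ of $V$.
\end{definition}

\begin{proposition}\label{prop:exact}
There is $c_0>0$ such that $\cD(p,c_0|p|)=0$ for all $p\in V\setminus\{0\}$ close to the origin.
\end{proposition}

We fix small constants $c_0$ and $\eta$, and argue by contradiction.

\subsection{An extremal ball}

Let $r_0\to0$. For $s>0$, and with $\vartheta=r/r_0-1$, define
\[
	\ell_s(r)=r\Big(\vartheta_+^2+\frac{s^3}{|\vartheta|+s}\cdot\frac{\Lambda(r_0)}{\Lambda(r)}\sqrt{\frac r{r_0}}\,\Big).
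\]
This will be a bound for the width of the necks, and $\alpha(r)\ell_s(r)$ a bound for their height. The latter decreases towards the origin. By \eqref{eq:order}, for $r\le2r_0$ we have $\ell_s(r)\gtrsim rs^3/(1+s)$ and
\begin{equation}\label{eq:ell}
	\ell_s(r')\lesssim\ell_s(r)+(r'-r)^2/r\qquad\text{if }r/2\le r'\le2r .
\end{equation}
Indeed, if $|\vartheta'|+s<\frac12(|\vartheta|+s)$, then $r'\approx r_0$ and $s\lesssim|\vartheta'-\vartheta|$.

Let $\ell_s(p,\rho)$ be the supremum of $\ell_s(|x|)$ on $B_{100\rho}(p)$. Consider the statement
\begin{equation}\tag{$*_s$}
	\cD(p,\rho)\le\eta\,\alpha(|p|)\,\ell_s(p,\rho)^{3/4}\rho^{1/4}
	\quad\text{if }|p|\le2r_0\text{ and }\ell_s(p,\rho)\le\rho\le c_0|p|.
\end{equation}
It is vacuous for large $s$. If it held for all $s$, Proposition~\ref{prop:exact} would follow. So there is $s$ such that $(*_s)$ holds, while $(*_{s/2})$ fails on some ball $B_\rho(p)$. We write
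\[
	r=|p|,\qquad\alpha=\alpha(r),\qquad\ell=\ell_s(p,\rho).
\]
Then $\rho\gtrsim\ell$ and
\begin{equation}\label{eq:fail}
	\cD(p,\rho)\gtrsim\alpha\,\ell^{3/4}\rho^{1/4}.
\end{equation}
If $\ell\approx r$, this would contradict Proposition~\ref{prop:order} and Remark~\ref{rmk:correct}. So $\ell=o(r)$. In particular, $s\to0$ and $\vartheta_+\to0$.

\subsection{Shape of the wings}

Consider a point $p'$ with $|p'|\approx r$ and $\ell_s(|p'|)\lesssim\ell$. We approach it through dyadic scales $\rho'$, from about $c_0r$ down to $C\ell$. At the top scale, $V$ is within $o(\alpha r)$ of two minimal graphs $t=u_1,u_2$, whose gradients differ by about $\alpha$.

As long as the curve $u_1=u_2$ passes within $O(\rho')$ of $p'$, we centre the next ball near this curve, and obtain a new pair of graphs from $(*_s)$. By \eqref{eq:ell}, its error is at most a constant times
\begin{equation}\label{eq:error}
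	\eta\,\alpha\,(\ell+\rho'^2/r)^{3/4}\rho'^{1/4}.
\end{equation}
The functions $u_1+u_2$ and $|u_1-u_2|$ of consecutive pairs agree up to this error. A difference of two minimal graphs solves a linear elliptic equation, so $u_1-u_2$ changes sign for the new pair as well. After relabelling, the two pairs therefore agree up to \eqref{eq:error}, in all scale-invariant interior norms. The changes of the gradients add up to $O(\eta\alpha)$. So, for small $\eta$, every pair crosses with a slope comparable to $\alpha$, along a nearly radial curve, and the process continues. Down to any scale $\rho'\gg\ell$, the total change is even $o(\alpha)$.

Suppose that, at some scale $\rho'$, the crossing curve is at a distance comparable to $\rho'$ from $p'$. Near $p'$, the two graphs are then separated by about $\alpha\rho'$, and $V$ is within $O(\eta\alpha\rho')$ of them. If $\eta$ is small, $V$ consists there of two smooth graphs. This follows from Proposition~\ref{prop:noneck} when $\alpha$ is small, and from Allard's theorem otherwise. By \eqref{eq:fail}, this does not happen for $p'=p$ and $\rho'\gg\rho$. So $p$ is within $O(\rho)$ of the crossing curves.

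\medskip

Now rescale by a length $d\gtrsim\rho$ with $\ell\ll d\lesssim r$. We keep the notation $\ell$ for the rescaled length, so that $\ell\to0$. Put the origin of $(y,t)$ on the crossing curve near $p$, and the $y_2$-axis along the crease. Let $\Omega$ be a fixed smooth bounded domain in the $y$-plane. We assume that a neighborhood of $\overline\Omega$ avoids the singular point and the other creases, and that $\ell_s\lesssim\ell$ on it.

\begin{lemma}\label{lem:wings}
There are minimal graphs $t=u_1,u_2$ over $\Omega$, and a uniformly Lipschitz curve $y_1=\xi(y_2)$ with $\xi\to0$, with the following properties.
\begin{enumerate}
	\item $u_1/\alpha\to h$ and $u_2/\alpha\to-h$, where $h$ is harmonic, $h(0,y_2)=0$, and $\beta(y_2)=\partial_1h(0,y_2)>0$. In the transversal case, $h$ is linear.
	\item Over $|y_1-\xi|\ge C\ell$, $V$ consists of two smooth graphs $t=u_i+\psi_i$, and
	\[
		|\psi_i|\lesssim\alpha\,\ell^{3/4},\qquad|\nabla\psi_i|\lesssim\alpha\,\big(\ell/|y_1-\xi|\big)^{3/4}.
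	\]
	\item In a ball of radius $\rho'\ge\ell$ centred at a point of $V$ near the curve, $V$ is within Hausdorff distance $O(\alpha\ell^{3/4}\rho'^{1/4})$ of vertical translates of the graphs of $u_1$ and $u_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many small disks. Patch the corresponding pairs with a partition of unity, and correct the result by Remark~\ref{rmk:correct}. This gives $u_1$ and $u_2$. Let $\xi$ interpolate the crossing curves at the scale $C\ell$. The balls used here have $\ell_s(p',\rho')\lesssim\ell$, so their errors are $O(\alpha\ell^{3/4}\rho'^{1/4})$. The estimates follow by summing over dyadic scales.
\end{proof}

Fix a large $K$, and call $|y_1-\xi|\le K\ell$ the \emph{core}. In the core, we redefine $\psi_i$ by linear interpolation in $y_1$. Let $W$ be the sum of the two Lipschitz graphs $t=u_i+\psi_i$. It agrees with $V$ outside the core. By Lemma~\ref{lem:wings}, for every $y_2$,
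\begin{equation}\label{eq:line}
	\int(|\nabla\psi_i|^2+\psi_i^2)\,dy_1\lesssim\alpha^2\ell\,\big(K^{-1/2}+o(1)\big),
\end{equation}
with a constant independent of $K$.

The area of a graph $t=u$ is $\int(1+\alpha^2\mathcal A(y,u/\alpha,\nabla u/\alpha))\,dA$, where $\mathcal A$ converges smoothly. So we can expand the first variation of $W$ in the $\psi_i$, uniformly in $\alpha$, for fields $Y+Z\partial_t$ such that $Y$ and $Z/\alpha$ are bounded smooth functions of $(y,t/\alpha)$.

\subsection{The extremal ball has the size of the necks}

\begin{lemma}\label{lem:size}
We have $\rho\lesssim\ell$.
\end{lemma}

\begin{proof}
Otherwise take $d=\rho$, and let $\Omega$ be the disk of radius $5$ about $p$. If the crease misses the disk of radius $3$, then $\cD(p,\rho)=0$. So it meets that disk. By Lemma~\ref{lem:wings}, $\psi_i/(\alpha\ell^{3/4})$ converges uniformly, and in $W^{1,1}$, to a function $w_i$. Off the line $y_1=0$, we have $\cL_iw_i=0$, where $\cL_i$ is the limit of the Jacobi operators of $u_i$.

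Let $X=Y(y)\partial_1+\alpha Z(y)\partial_t$, with $Y$ and $Z$ fixed and supported near this line. Over each disk of radius $K\ell$ in the core, $V$ is within $O(\alpha K\ell)$ of a leaf. So
\[
	W'(X)=W'(X)-V'(X)=O(\alpha^2K\ell).
\]
This follows from \eqref{eq:variation} in the flat case, and from the area bound in the transversal case. We divide by $\alpha^2\ell^{3/4}$ and expand $W'(X)$. The quadratic terms disappear by \eqref{eq:line}, leaving
\[
	\langle\cL_1w_1,Z-Y\partial_1h\rangle+\langle\cL_2w_2,Z+Y\partial_1h\rangle=0 .
\]
Since $\partial_1h\ne0$, the two test functions are arbitrary. So $\cL_iw_i=0$ in $\Omega$. By Remark~\ref{rmk:correct}, there are minimal graphs within $o(\alpha\ell^{3/4})$ of $u_i+\alpha\ell^{3/4}w_i$. They contradict \eqref{eq:fail}.
\end{proof}

\subsection{Local models}

Take $z$ on the curve $y_1=\xi(y_2)$, and rescale about $z$ by $\ell$. We attach a number $c(z)\ge0$ to the limit.

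In the flat case, apply Proposition~\ref{prop:limit} on larger and larger disks, dividing heights by $\alpha$. By Lemma~\ref{lem:wings}(3), $m_\infty$ and $v-\beta|y_1|$ are $O(1+|y|^{1/4})$. So $m_\infty$ and $q$ are constant. By Remark~\ref{rmk:crease}, up to a translation,
\[
	v=c(z)+\beta|y_1| .
\]

In the transversal case, Lemma~\ref{lem:limits} shows that the limit is a pair of crossing planes or a Scherk surface, with axis in the direction $\partial_2$. For planes we put $c(z)=0$. For a Scherk surface, consider the part within distance $T$ of the axis. Let $\nu_2=\langle\nu,\partial_2\rangle$, and let $\mathcal F>0$ be twice the integral of $\nu_2^2$ per unit length of the axis. By stationarity for the field $y_1\partial_1+t\partial_t$, the integral of $1+\nu_2^2$ per unit length is $4T+o(1)$ as $T\to\infty$. So the flux of $\nabla y_2$ through each cross-section, which is the integral of $1-\nu_2^2$ per unit length, is
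\begin{equation}\label{eq:flux}
	4T-\mathcal F+o(1).
\end{equation}
We put $c(z)=\mathcal F/(4\beta\alpha^2)$. For a given angle, this is proportional to the period.

In both cases, $c(z)=0$ implies that $\cD=o(\alpha\ell)$ on balls of radius $O(\ell)$ near $z$. Conversely, $(*_s)$ bounds the size of the necks. If $z$ is at distance $r'$ from the singular point, then in the original units
\begin{equation}\label{eq:cbound}
	c(z)\lesssim\frac{\alpha(r')\,\ell_s(r')}{\alpha\,\ell},
\end{equation}
with a constant independent of $\Omega$.

\subsection{The size of the necks is constant}

\begin{lemma}\label{lem:constant}
Assume that $z_0$ and $z_1$ converge to the ends of a segment of the crease contained in $\Omega$. Then $c(z_0)=c(z_1)$.
\end{lemma}

\begin{proof}
Let $y_1=\xi_0(y_2)$ be the curve $u_1=u_2$. The vector field
\[
	X_0=Y_0+\Big(Y_0u_2+(t-u_2)\frac{Y_0(u_1-u_2)}{u_1-u_2}\Big)\partial_t,\qquad Y_0=\partial_2+\xi_0'\,\partial_1,
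\]
is smooth and tangent to the graphs of both $u_1$ and $u_2$. In the variables $(y,t/\alpha)$, it converges to $\partial_2+t\,(\partial_2h/h)\,\partial_t$. On the crease, $\partial_2h/h=\beta'/\beta$.

Choose $\varphi(y_2)$ with compact support, such that $(\beta\varphi)'$ is the difference of two bump functions of width $\ell$ and unit integral, placed at $z_0$ and $z_1$. Then $\int(|\varphi|+|\varphi'|)\,dy_2\lesssim1$. Let $X$ be $\varphi X_0$, cut off in $y_1$ at a fixed distance from the crease. We compute $W'(X)$ in two ways.

The first variation of a graph is the integral of its mean curvature against the normal component of $X$. Both factors vanish for the graph of $u_i$. So $W'(X)$ vanishes to second order in the $\psi_i$. Written in terms of first derivatives, its integrand is linear in $\varphi$ and $\varphi'$. Hence, by \eqref{eq:line},
\begin{equation}\label{eq:first}
	|W'(X)|\lesssim\alpha^2\ell\,\big(K^{-1/2}+o(1)\big).
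\end{equation}

Next, $W'(X)=W'(X)-V'(X)$ is an integral over the core. We split it with a partition of unity in $y_2$ at the scale $\ell$, and evaluate each piece on its local model. We claim that the result per unit length, divided by $\alpha^2\ell$, is
\begin{equation}\label{eq:cell}
	4c\,(\beta\varphi)'+\big(O(K^{-1/2})+o(1)\big)\sup(|\varphi|+|\varphi'|),
\end{equation}
the supremum being taken over the piece. The error is uniform, since every sequence of pieces has a local model.

In the flat case we use \eqref{eq:variation}. Up to negligible terms,
\[
	\cI_X(P)=\frac{\varphi'}2\,(P_1^2-P_2^2)+\frac{\beta'}\beta\,\varphi\,|P|^2 .
\]
Across the core, which has width $2K$, the limit sheets of $W$ have slopes $\pm(\beta+c/K)$ in $y_1$ and $O(1/K)$ in $y_2$. The limit sheets of $V$ have slopes $\pm\beta$. The difference contributes $4\beta c\,\varphi'+8c\,\beta'\varphi$, up to $O(1/K)$. By Proposition~\ref{prop:limit}(3), the necks of $V$ carry the additional stress $v\,\Delta v\cdot\operatorname{Id}$, which is $2\beta c\cdot\operatorname{Id}$ per unit length. It contributes $-4c\,\beta'\varphi$. The sum is \eqref{eq:cell}.

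In the transversal case, $\beta$ is constant, and the divergence of $X$ is $\varphi'(1-\nu_2^2)$ up to negligible terms. So we compare the fluxes of $\nabla y_2$. A cross-section of the limit of $W$ consists of two curves, each at bounded distance from a line through the axis. By \eqref{eq:line}, its flux within distance $T$ of the axis is $4T+O(K^{-1/2})$ for large $T$. Subtracting \eqref{eq:flux} gives \eqref{eq:cell} again.

Summing over the pieces, we find
\[
	W'(X)=\alpha^2\ell\,\big(4c(z_0)-4c(z_1)+O(K^{-1/2})+o(1)\big).
\]
We compare with \eqref{eq:first} and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
By Lemma~\ref{lem:size} and \eqref{eq:ell}, we have $\rho\approx\ell\approx\ell_s(r)$. Take $d=r(|\vartheta|+s)$. Then $\ell\ll d$. Indeed, either $d\approx r$, or $\vartheta\to0$ and $\ell\lesssim r(|\vartheta|+s)^2$. Let $z_0$ be the point of the curve $y_1=\xi$ nearest to $p$. By \eqref{eq:fail}, $c(z_0)>0$.

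For a large fixed $R$, put $r'=r/(1+R(|\vartheta|+s))$. The formula for $\ell_s$ shows that $\ell_s\le C_R\,\ell$ within distance $d/C_R$ of the interval $[r',r]$, and that
\[
	\alpha(r')\,\ell_s(r')\le CR^{-1/2}\alpha\,\ell
\]
with $C$ independent of $R$. So we may take for $\Omega$ a thin neighborhood of the corresponding segment of the crease. Let $z_1$ be its inner end. By Lemma~\ref{lem:constant} and \eqref{eq:cbound},
\[
	c(z_0)=c(z_1)\le CR^{-1/2}.
\]
This is a contradiction for large $R$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:limits}, the density at $p$ is $1$ or $2$. The first case is Allard's theorem. In the second case we put $p=0$, and we may assume that $\Lambda>0$.

By Propositions~\ref{prop:order} and~\ref{prop:exact}, $V$ is near each crease the sum of two smooth minimal graphs that cross transversally, and it is smooth elsewhere. So in a punctured ball, $V$ is a properly immersed minimal surface. Its rescalings converge, smoothly as immersions, to a sum of two planes. Hence $|x|$ has no critical points near the origin, and the surface is a finite union of annuli. Their level curves $|x|=r$ have total length $O(r)$, so each annulus is conformally a punctured disk. The bounded conformal harmonic immersion extends across each puncture. The multiplicities at the punctures add up to $\Theta(0)=2$. This leaves cases (2) and~(3).
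\end{proof}

\appendix

\section{Multiplicity of the projection}

We prove \eqref{eq:mult} by a standard stopping argument; compare~\cite{almgren}. Let $D_\rho$ be the disk of radius $\rho$ about a point $y$, and let $\bar n(\rho)$ be the $\sigma$-measure of the part of $V$ over $D_\rho$, divided by $\pi\rho^2$.

Assume that $\bar n(2\rho)\le3$ and $\int_{D_{2\rho}}e\le\eta\rho^2$. If $\eta$ is small, then $\bar n(\rho)$ and $\bar n(\rho/2)$ are within $1/4$ of the same integer. Indeed, by monotonicity, the part of $V$ over $D_{3\rho/2}$ is covered by a bounded number of balls of radius $\rho$. As $\eta\to0$, each cluster of such balls converges, after rescaling, to horizontal planes with integer multiplicities.

For a fixed radius, $\bar n\to2$. So $|\bar n-2|\le1/4$ at all smaller dyadic radii, until we reach one with $\int_{D_{2\rho}}e>\eta\rho^2$. For almost every $y$ where this never happens, differentiation of measures gives $n(y)=2$.

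At a stopping radius, $\rho\lesssim\delta$ because $\int e\lesssim\delta^2$. The area of $V$ over $D_{10\rho}$ is $O(\rho^2)$, so the Cauchy--Schwarz inequality gives
\[
	\int_{D_{10\rho}}|n-2|\,dy\lesssim\rho^2\lesssim\int_{D_{2\rho}}e^2 .
\]
Vitali's covering lemma now yields \eqref{eq:mult}.

\end{document}
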